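# Complete energy cascades for cubic wave equations on the three-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global solutions of defocusing cubic wave equations on $\mathbb S^3$ and on the hemisphere whose $H^s\times H^{s-1}$ norms are comparable to $t^{2(s-1)/3}$ for $1<s<8/7$. All the energy above an equilibrium escapes to infinite frequency. The equations include arbitrarily small lower-order perturbations of the conformally invariant cubic wave equation. They also include $\phi_{tt}-\Delta\phi+\mu\phi+\phi^3=0$ on $\mathbb S^3$ for all but countably many $\mu$ in an interval of negative values. For the unperturbed conformal flow we prove arbitrarily large finite growth.

## 1. Introduction

The conformal flow

$$in\,\dot a_n=\sum_{n+j=k+l}\min(n,j,k,l)\,\bar a_ja_ka_l\qquad(n,j,k,l\ge1)\tag{1.1}$$

is the resonant system of $\phi_{tt}-\Delta\phi+\phi+\phi^3=0$ on $\mathbb S^3$. It was introduced in [1] to study energy transfer by confined waves, and [1] asks whether it has weakly turbulent solutions. Bizoń, Hunik-Kostyra and Pelinovsky [2,3] proved a sharp bound for its Hamiltonian and studied the stability of its stationary states.

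The underlying question is Bourgain's [4]: can a solution of a defocusing Hamiltonian PDE on a compact manifold have unbounded Sobolev norms? The closest known results are the following.

- For cubic NLS on $\mathbb T^2$, arbitrarily large finite growth was proved in [5]. Chen [6] recently constructed unbounded orbits, with subpolynomial rates.
- Unbounded orbits exist for the integrable Szegő equation [7] and a perturbation of it [8]. Using explicit solutions from [8], Chen [9] obtained exponential growth for the nonlocal half-wave equation on the circle, for $1/2<s<3/2$.
- For second-order wave equations, Bourgain [10] obtained unbounded orbits after replacing the Laplacian by a spectrally designed operator. Kehle and Moschidis [11] proved finite norm inflation for a quasilinear equation on Schwarzschild–AdS and on perturbed hemispheres. They explain that their method does not apply to power nonlinearities.

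To my knowledge, no unbounded orbit was known for an energy-subcritical defocusing wave equation with the true Laplacian and a local nonlinearity on a compact manifold. We construct such orbits, with a power rate.

Let $r$ be the distance from the north pole, and let $V,W$ be smooth real radial functions on $\mathbb S^3_+=\{r\le\pi/2\}$. Consider real radial solutions of

$$\phi_{tt}-\Delta\phi+(1+V)\phi+W\phi^2+\phi^3=0,\qquad \phi|_{r=\pi/2}=0.\tag{1.2}$$

Write $\|\phi(t)\|_{\mathcal H^s}=\|\phi\|_{H^s}+\|\phi_t\|_{H^{s-1}}$, using the Dirichlet Sobolev scale on the hemisphere. Let $(2\omega_n)^2$, $n\ge1$, be the radial Dirichlet eigenvalues of $-\Delta+1+V$. Put $\delta_n=\omega_n-n$, which vanishes when $V=0$.

**Theorem 1.** *Assume:*

- *(H1) $W(0)\neq0$;*
- *(H2) $\int_0^{\pi/2}V\,dr<0$, and $0<\omega_n<n$ for all $n$;*
- *(H3) no sum of at most four terms $\pm\delta_n$, with repetitions allowed, is a nonzero integer.*

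*Then (1.2) has a global solution such that, for every $0\le s<8/7$,*

$$\|\phi(t)\|_{\mathcal H^s}\asymp_s(1+t)^{\frac23(s-1)}\qquad(t\ge0).$$

*Its energy is a universal constant times $|\int_0^{\pi/2}V\,dr|$.*

In particular, the solution tends to zero in $L^2$ although its energy is conserved and the domain is compact.

**Theorem 2.**

*(a) Theorem 1 applies to $\phi_{tt}-\Delta\phi+\mu\phi+c\phi^2+\phi^3=0$ on $\mathbb S^3_+$ for every $0\le\mu<1$ and $c\ne0$. The same growth occurs on $\mathbb S^3$ with $c\cos r$ in place of $c$.*

*(b) There is $\mu_0<-3$ such that, for all but countably many $\mu\in(\mu_0,-3)$, the equation*

$$\phi_{tt}-\Delta\phi+\mu\phi+\phi^3=0\quad\text{on }\mathbb S^3$$

*has a solution with $\|\phi(t)\|_{\mathcal H^s}\asymp(1+t)^{2(s-1)/3}$ for $t\ge 0$ and $1<s<8/7$.*

The data have finite regularity, and the exactly conformal equation $V=W=0$ is not covered. For its resonant system we prove a weaker statement. Write $\|a\|_s^2=\sum n^{2s}|a_n|^2$ for the norm of $h^s$.

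**Theorem 3.** *For every $s>2$ and $\delta>0$, there are a smooth solution of (1.1) and a time $T$ with $\|a(0)\|_s<\delta$ and $\|a(T)\|_s>1/\delta$.*

**The mechanism.** The solution in Theorem 1 is a thin spherical wave that refocuses at the pole again and again. Let $\lambda$ be its frequency, $m\asymp1/\lambda$ its action and $\psi$ its phase. The averaged Hamiltonian is roughly

$$K=-m^2\mathcal D+m^{5/2}\cos\psi .$$

At one critical energy, $\mathcal D\ge0$ is the deficit in a sharp inequality for the Hamiltonian of (1.1). If $K=0$ and $\psi\approx\pi/2$, then $\dot m\approx-m^{5/2}$, so $\lambda\asymp t^{2/3}$. Since $5/2>2$, the phase $\pi/2$ attracts backward in time. We make this rigorous with a virial inequality that requires neither a formula for the optimizers nor their nondegeneracy.

Constructing the solution backward in time follows Merle [12]. The monotone quantity is in the spirit of Chetaev's instability functions and the energy–virial method of [13].

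## 2. Normal form

Put $x=2r$, $v=\phi\sin r$, $\sigma=2\sin(x/2)$ and $g=W/2$, and take twice the old time as the new time. Then (1.2) becomes

$$v_{tt}-v_{xx}+\tfrac14Vv+F=0,\qquad F=\frac{gv^2}{\sigma}+\frac{v^3}{\sigma^2},$$

on $(0,\pi)$ with Dirichlet conditions. Changing the sign of $\phi$ if necessary, assume $g(0)>0$.

Let $u_n$ be the normalized eigenfunctions and $u_n^0=\sqrt{2/\pi}\sin nx$. The classical Sturm–Liouville asymptotics [14] are

$$\omega_n^2=n^2-2\beta+O(n^{-2}),\qquad u_n=u_n^0+n^{-1}\zeta(x)\cos nx+O(n^{-2}).\tag{2.1}$$

Here $\zeta$ is smooth, the last remainder has derivative $O(n^{-1})$, and $-2\beta<0$ is the mean of $V/4$.

Set $z_n=(\langle v,u_n\rangle+i\omega_n^{-1}\langle v_t,u_n\rangle)/\sqrt2$. Then $\|z\|_s\asymp\|\phi\|_{\mathcal H^s}$ for $0\le s\le2$, and

$$\dot z=-i\omega z+\mathcal X_U(z),\qquad \mathcal X_U=-i\omega^{-1}\partial_{\bar z}U,\qquad U=\int_0^\pi\Big(\frac{gv^3}{3\sigma}+\frac{v^4}{4\sigma^2}\Big)dx .$$

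By Hardy's inequality, $\mathcal X_U$ is a continuous polynomial on $h^1$. Since $U$ is bounded below, the conserved energy $\mathcal E=\sum\omega_n^2|z_n|^2+U$ controls $\|z\|_1$. So the flow is global and continuous on $h^1$.

Define $|z|_\lambda=\|z\|_1+\lambda\|z\|_0$ and

$$H(a)=\sum_{j+k=l+n}\min(j,k,l,n)\,a_ja_k\bar a_l\bar a_n,\qquad Z(a)=\sum_{j,k}a_ja_k\bar a_{j+k},\qquad P(a)=\sum n\omega_n|a_n|^2 .$$

Put $\beta_n=\omega_n(n-\omega_n)=\beta+O(n^{-2})$. By (H2), $\inf\beta_n>0$.

**Lemma 2.1.** *There are a polynomial map $z\mapsto a$ and a Hamiltonian*

$$K(a)=-\sum\beta_n|a_n|^2+c_4H(a)+c_3\operatorname{Re}Z(a)+\mathcal R(a),\qquad c_3,c_4>0,$$

*with $c_4$ universal, having the following properties.*

*(i) $K$ is invariant under $a_n\mapsto e^{in\theta}a_n$. The remainder $\mathcal R$ is a sum of a cubic and a quartic form, with multilinear norms $O(\lambda^{-3})$ with respect to $|\cdot|_\lambda$, for all $\lambda\ge1$.*

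*(ii) If $z$ is a solution with $|z(t_0)|_\lambda\lesssim1$, then on $I=[t_0-1,t_0+1]$ we have $\|z\|_0\asymp\|z(t_0)\|_0$ and*

$$|a-z|_\lambda+|P(a)-\mathcal E|\lesssim\lambda^{-1},$$

$$\dot a=\mathcal X_{P+K}(a)+\mathfrak e,\qquad \int_I|\mathfrak e|_\lambda\,dt\lesssim\lambda^{-2}.\tag{2.2}$$

*Proof.* **Linear estimates.** On time intervals of bounded length, linear solutions satisfy

$$\|v\|_{L^\infty_tL^2_x}+\|v\|_{L^\infty_xL^2_t}\lesssim\|z\|_0,\qquad\|v/\sigma\|_{L^2_tL^\infty_x}\lesssim\|z\|_1.\tag{2.3}$$

The $L^\infty_xL^2_t$ bound is Bessel's inequality for the separated frequencies $\omega_n$. For the last bound with $V=0$, write $v=\int_{t-x}^{t+x}w$ with $w\in L^2(\mathbb T)$ and apply the maximal theorem, as in [15]. Duhamel's formula extends it to general $V$.

Consider the four-linear form of $U$ evaluated on linear solutions and integrated over a unit time interval. By (2.3) it is bounded by

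$$C\|z^1\|_0\|z^2\|_0\|z^3\|_1\|z^4\|_1.\tag{2.4}$$

The trilinear form obeys the same bound without the last factor. By duality, the corresponding vector fields have multilinear norms $O(\lambda^{-1})$ in $|\cdot|_\lambda$.

**Nonlinear estimates.** In the situation of (ii), $\|F\|_{L^2}\lesssim1$, so $\|v/\sigma\|_{L^2_IL^\infty_x}\lesssim1$. Also

$$\|F\|_{L^2}\lesssim(1+\|v/\sigma\|_{L^\infty}^2)\|v\|_{L^2},\qquad \|F\|_{H^1_0}\lesssim(1+\|v/\sigma\|_{L^\infty}^2)\|v\|_{H^1}.$$

Gronwall's inequality gives $\|z\|_0\asymp\|z(t_0)\|_0$, and hence

$$\int_I\|F\|_{L^2}\lesssim\lambda^{-1},\qquad\int_I\|F\|_{H^1_0}\lesssim1.\tag{2.5}$$

Now $\|v\|_{L^\infty}\lesssim\lambda^{-1/2}$, so $U=O(\lambda^{-1})$. Duhamel's formula and (2.3) give $\int_Iv^2dt\lesssim\min(\lambda^{-1},\sigma)^2$. Therefore

$$\int_I\|F\|_{H^{-1}}\lesssim\iint\sigma^{1/2}|F|\lesssim\int_0^\pi\min(\lambda^{-1},\sigma)^2\big(\sigma^{-1/2}+\lambda^{-1/2}\sigma^{-3/2}\big)dx\lesssim\lambda^{-2}.$$

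Together with (2.5), this shows $\int_I|\mathcal X_U(z)|_\lambda\lesssim\lambda^{-1}$.

**Averaging.** Since $\delta_n\to0$, the sums in (H3) form a compact set. So there is $c_0\in(0,1)$ such that, for sums of at most four terms, $|\sum\pm\omega_{n_i}|\ge c_0$ whenever $\sum\pm n_i\ne0$.

Choose a real even Schwartz function $\kappa$ with $\int\kappa=1$ and Fourier transform supported in $(-c_0,c_0)$. Put $k(s)=\mathbf 1_{s>0}-\int_{-\infty}^s\kappa$ and

$$\bar U(z)=\int\kappa(s)U(e^{-i\omega s}z)\,ds,\qquad C(z)=\int k(s)e^{i\omega s}\mathcal X_U(e^{-i\omega s}z)\,ds.$$

Define $a=z+C(z)$ and $K=-\sum\beta_n|a_n|^2+\bar U(a)$. Only monomials with $\sum\pm n_i=0$ survive in $\bar U$, which gives the invariance. Since $k'$ is the Dirac mass minus $\kappa$, differentiating $e^{i\omega t}a$ gives the equation in (2.2) with

$$\mathfrak e=\mathcal X_{\bar U}(z)-\mathcal X_{\bar U}(a)+dC(z)\mathcal X_U(z).$$

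Both $C$ and $\mathcal X_{\bar U}$ have norm $O(\lambda^{-1})$. This proves (ii).

**The coefficients.** Let $v$ be a linear solution and $v^0$ the solution for $V=0$ with the same coordinates $z$. By (2.1), their initial data differ by $O(\|z\|_0)$ in $H^1\times L^2$. Also $\|Vv\|_{L^2}\lesssim\|z\|_0$. Hence

$$\|(v-v^0)/\sigma\|_{L^2([s,s+1];L^\infty)}\lesssim(1+|s|)\|z\|_0 .$$

As in (2.4), replacing $v$ by $v^0$ in $\bar U$ costs $O(\lambda^{-3})$. For $v^0$, the $\kappa$-average is the average over one period.

The integral $\int_0^\pi\sigma^{-2}\sin jx\sin kx\sin lx\sin nx\,dx$ equals $\frac\pi4\min(j,k,l,n)$ if $j+k=l+n$, and vanishes if $n=j+k+l$. This is the Clebsch–Gordan computation underlying (1.1); see [1].

Next, $4\sin jx\sin kx\sin(j+k)x=\sin2jx+\sin2kx-\sin2(j+k)x$, so

$$\int_0^\pi\frac g\sigma\sin jx\sin kx\sin(j+k)x\,dx=\frac\pi8g(0)+O\Big(\frac1{\min(j,k)}\Big).$$

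The error defines a bounded trilinear form on $\ell^2$, which has norm $O(\lambda^{-3})$ for $|\cdot|_\lambda$. This proves (i). ∎

## 3. The variational problem

Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2((0,\infty),d\xi)$. Let $X\subset L^1$ be the space with norm $\|f\|_X^2=\|f\|^2+\|\xi f\|^2$. Define

$$H(f_1,f_2,f_3,f_4)=\int_{\xi_1+\xi_2=\xi_3+\xi_4}\min_j\xi_j\;f_1(\xi_1)f_2(\xi_2)\overline{f_3(\xi_3)f_4(\xi_4)}\,d\xi_2d\xi_3d\xi_4,$$

$$H(f)=H(f,f,f,f),\qquad Z(f)=\iint f(\xi)f(\xi')\overline{f(\xi+\xi')}\,d\xi\, d\xi'.$$

Define $\mathcal N(f)$ by $\int\mathcal N(f)\bar k=H(f,f,f,k)$, and put

$$\mathcal D(f)=\|f\|^2-\tfrac12H(f),\qquad G(f)=(1+\xi^2)f-\mathcal N(f).$$

Thus $G=\nabla(\|f\|_X^2-\frac12H)$, where $\nabla=\partial/\partial\bar f$.

The dilations $T_sf=e^{3s/2}f(e^s\xi)$ have generator $\Lambda=\xi\partial_\xi+\frac32$. They preserve $\|\xi f\|$. They multiply $\|f\|^2$ and $H$ by $e^{2s}$, $\int\xi|f|^2$ by $e^s$, and $Z$ by $e^{5s/2}$.

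For $1\le\lambda<\infty$, let $f_n$ be the mean of $f$ on the cell $((n-1)/\lambda,n/\lambda]$. Put $H_\lambda(f)=\lambda^{-4}H((f_n))$ and $Z_\lambda(f)=\lambda^{-2}Z((f_n))$, and write $H_\infty=H$. A *modulation* multiplies $f$ by $e^{i(\psi-n\theta)}$ on the $n$-th cell, or by $e^{i(\psi-\xi\theta)}$ if $\lambda=\infty$. Modulations preserve $H_\lambda$.

The forms $Z_\lambda$ are uniformly bounded on $X$, and by density they converge pointwise to $Z$. We need three facts about $H$. In the first two, $f_1$ may occupy any slot:

$$|H_\lambda(f_1,\dots,f_4)|\lesssim\|(\xi+\lambda^{-1})f_1\|\prod_{j\ge2}\|f_j\|_X,\tag{3.1}$$

$$|(H_\lambda-H)(f_1,\dots,f_4)|\lesssim\lambda^{-1}(\|f_1\|_X+\|\Lambda f_1\|_X)\prod_{j\ge2}\|f_j\|_X.\tag{3.2}$$

**(C)** *$H(f_1,\dots,f_4)\to0$ if each argument is either fixed or weakly null in $X$, and both kinds occur.*

Estimate (3.1) is Young's inequality. For (3.2), write both forms as integrals in $\xi_2,\xi_3,\xi_4$, extending $f_1$ by zero. The coefficients of $f_2\bar f_3\bar f_4$ differ by at most

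$$C\lambda^{-1}|f_1(\xi_1)|+C\int_{|\xi-\xi_1|\le3/\lambda}(|f_1|+|\xi f_1'|)\,d\xi .$$

This function of $\xi_1$ has $L^1$ norm $\lesssim\lambda^{-1}(\|f_1\|_X+\|\Lambda f_1\|_X)$, and Young's inequality applies again.

For (C), let $\Gamma_f$ be the Hankel operator on $L^2(0,\infty)$ with kernel $f(x+y)$. Then

$$H(f_1,\dots,f_4)=\operatorname{Tr}(\Gamma_{f_1}\Gamma_{f_3}^*\Gamma_{f_2}\Gamma_{f_4}^*),\qquad\|\Gamma_f\|_{HS}^2=\int\xi|f|^2.$$

If $f\rightharpoonup0$ in $X$ and $u\in L^2$, then $\Gamma_fu\to0$ pointwise with majorant $C/(1+x)$. So $\Gamma_f\to0$ strongly, and likewise $\Gamma_f^*$. In the trace, some such factor is adjacent to a fixed Hilbert–Schmidt factor, which proves (C). In particular, $d\mathcal N(f):X\to X^*$ is compact.

The same trace formula holds for sequences, with the Hankel matrix $(a_{j+k+1})_{j,k\ge0}$. The norm of a Hankel operator is at most the supremum of its symbol. Hence

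$$H_\lambda(f)\lesssim\|f\|_X^2\,\sup\Big\{\Big|\int\tilde f\,\Big|^2:\ \tilde f\text{ a modulation of }f\Big\}.\tag{3.3}$$

**Lemma 3.1.** *There is $M>0$ with the following properties.*

*(a) $H(f)\le\frac2M\|f\|^2\|\xi f\|^2\le\frac1{2M}\|f\|_X^4$. The set*

$$\mathcal M=\{S\ge0:\ \|S\|_X^2=H(S)=2M\}$$

*is nonempty and compact in $X$. Each $S\in\mathcal M$ satisfies $G(S)=0$, $\|S\|^2=\|\xi S\|^2=M$ and $0<S\lesssim\xi$.*

*(b) As $\lambda\to\infty$, $H_\lambda(f)\le(\frac1{2M}+o(1))\|f\|_X^4$. If moreover $\|f\|_X^2\to2M$ and $H_\lambda(f)\to2M$, then after modulations $\operatorname{dist}_X(f,\mathcal M)\to0$.*

*(c) For $S\in\mathcal M$, the operator $\mathcal L_Sq=-i\,dG(S)(iq)$ on real functions is nonnegative. Its kernel is spanned by $S$ and $\xi S$.*

*Proof.* Let $1/(2M)$ be the largest possible limit of $H_{\lambda_k}(f^k)$ with $\|f^k\|_X=1$ and $\lambda_k\to\infty$, allowing $\lambda_k=\infty$. Take any sequence attaining it. By (3.3), after modulations and passing to a subsequence, $f^k\rightharpoonup f\neq0$. By (3.2), density and (C),

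$$H_{\lambda_k}(f^k)=H(f)+H_{\lambda_k}(f^k-f)+o(1).$$

With $y=\|f\|_X^2\in(0,1]$, this gives $1\le y^2+(1-y)^2$, so $y=1$. Thus the convergence is strong and $f$ maximizes $H/\|\cdot\|_X^4$. Optimizing over dilations gives the first inequality in (a), and shows $\|f\|=\|\xi f\|$ for maximizers.

If $f$ is a maximizer, so is $|f|$. After normalization both solve $G=0$, so both are continuous and $O(\xi)$. The equation shows that the open set $O=\{|f|>0\}$ contains $(O+O-O)\cap(0,\infty)$. Hence $O=(0,\infty)$.

The equality $H(f)=H(|f|)$ forces the phase $\alpha$ of $f$ to satisfy $\alpha(\xi_1)+\alpha(\xi_2)=\alpha(\xi_3)+\alpha(\xi_4)$ whenever $\xi_1+\xi_2=\xi_3+\xi_4$. So $\alpha$ is affine. This proves (b). Nonnegative sequences need no modulation in (3.3), so $\mathcal M$ is compact.

For (c), write $q=S\alpha$. Expanding the square below and using $G(S)=0$ gives

$$\langle\mathcal L_Sq,q\rangle=\frac14\int\min_j\xi_j\prod_jS(\xi_j)\,\big(\alpha(\xi_1)+\alpha(\xi_2)-\alpha(\xi_3)-\alpha(\xi_4)\big)^2 .$$

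This vanishes exactly when $\alpha$ is affine. ∎

Call $S$ *regular* if $\|\xi^2S\|+\sum_{j\le3}\|\Lambda^jS\|_X\lesssim1$.

**Lemma 3.2.** *If $f$ is close enough to $\mathcal M$, there is a regular $S$ with $\|f-S\|_X\le2\|G(f)\|_{X^*}$.*

*Proof.* By compactness it suffices to work near one $S_0\in\mathcal M$. Approximate the compact operator $(1+\xi^2)^{-1}d\mathcal N(S_0)$ on $X$, to within $1/4$, by a real-linear finite-rank operator $\mathcal F$ with $C_c^\infty$ kernel. For $f$ near $S_0$, the map

$$S\mapsto(1+\xi^2)^{-1}\mathcal N(S)+\mathcal F(f-S)$$

is a $\frac12$-contraction of a small ball around $S_0$. It moves $f$ by $\|G(f)\|_{X^*}$, which gives the distance bound for its fixed point $S$. The bound on $\|\xi^2S\|$ follows from (3.1).

Since $\mathcal N$ commutes with $T_s$, the function $T_sS$ is a fixed point of

$$S'\mapsto(1+e^{2s}\xi^2)^{-1}\mathcal N(S')+T_s\mathcal F(f-T_{-s}S').$$

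This map is smooth in $(s,S')$. The implicit function theorem therefore bounds the $s$-derivatives of $T_sS$ at $s=0$. ∎

## 4. A virial inequality

Let $\mathbb E$ denote the average over a centered Gaussian variable $s$ of variance $h^2$. Put

$$\Lambda_h=\mathbb E\,\frac{T_s-T_{-s}}{2s},\qquad A_h=\mathbb E\,T_s,\qquad Y_h=\xi\Lambda_h\xi^{-1}.$$

For a unitary group $e^{isB}$, the first two averages equal $i\int_0^Be^{-h^2u^2/2}du$ and $e^{-h^2B^2/2}$. Now $T_s$ is unitary on $L^2(\xi^2d\xi)$, and $\xi T_s\xi^{-1}=e^{-s}T_s$ is unitary on $L^2$. Consequently, as $h\to0$:

- $\Lambda_h$ is antisymmetric on $L^2(\xi^2d\xi)$, and $Y_h$ is antisymmetric on $L^2$.
- On both spaces, $\|\Lambda_h\|\lesssim1/h$ and $Y_h=\Lambda_h-A_h+O(h)$.
- On both spaces, $A_h$ is within $O(h)$ of a nonnegative contraction, and $A_h,A_h^*\to1$ strongly.

**Lemma 4.1.** *Let $\epsilon\to0$ and $h\asymp\epsilon^{2/3}$. Suppose $f=p+iq=S+w$, where $p,q,S$ are real, $S$ is regular, $\operatorname{dist}_X(S,\mathcal M)\to0$, and $\|w\|_X+\|G(f)\|_{X^*}\lesssim\epsilon$. Then*

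$$\|\Lambda_hp-\Lambda S\|_X+\|Y_hq\|_X\lesssim\epsilon^{1/3},\qquad\langle\xi p,\Lambda_hp\rangle=\tfrac12\langle\xi p,p\rangle+O(h^2),\tag{4.1}$$

$$\langle\operatorname{Re}G(f),\Lambda_hp\rangle+\langle\operatorname{Im}G(f),Y_hq\rangle\le\mathcal D(f)+o(\epsilon^2).\tag{4.2}$$

*Proof.* Regularity gives $\Lambda_hS=\Lambda S+O(h^2)$, and the first bound in (4.1) follows. The group $e^{-s/2}T_s$ is unitary on $L^2(\xi\,d\xi)$ and moves $p$ by $O(|s|+\epsilon)$. Hence

$$\Big\langle\xi p,\frac{T_s-T_{-s}}{2s}p\Big\rangle=\frac{\sinh(s/2)}{s}\big(\langle\xi p,p\rangle+O(s^2+\epsilon^2)\big),$$

which gives the second.

It suffices to prove (4.2) along a subsequence of any given sequence. So assume $S\to S_0\in\mathcal M$. Then $\Lambda S$ also converges, because $\Lambda^2S$ is bounded.

Let $B$ be one of $\|f\|^2$, $\|\xi f\|^2$, $H(f)$. Then $B\circ T_s=e^{\nu s}B$ with $\nu=2,0,2$ respectively. Put

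$$B_1=\nu\,d^2B(S)-d^3B(S)(\Lambda S,\cdot,\cdot).$$

Expand in $s$ the identities

$$dB(S)T_sw=e^{\nu s}dB(T_{-s}S)w,\qquad d^2B(S)(w,T_sw)=e^{\nu s}d^2B(T_{-s}S)(T_{-s}w,w).$$

Averaging gives

$$dB(S)\Lambda_hw=\nu\,dB(S)w-d^2B(S)(\Lambda S,w)+O(h^2\epsilon),$$

$$d^2B(S)(w,\Lambda_hw)=\tfrac12B_1(A_hw,w)+O(h\epsilon^2).$$

Also $dB(S)\Lambda S=\nu B(S)$. In the Taylor expansion at $S$ of the left side below, the terms of order at least three in $w$ are $O(\epsilon^3/h)$. Therefore

$$dB(f)(\Lambda S+\Lambda_hw)=\nu B(f)+\tfrac12B_1((A_h-1)w,w)+o(\epsilon^2).$$

We examine the $B_1$ term in each case.

- For $\|\xi f\|^2$, it vanishes.
- For $\|f\|^2$, it equals $2\operatorname{Re}\langle(A_h-1)w,w\rangle\le Ch\epsilon^2$.
- For $H$, it is $o(\epsilon^2)$. Indeed $B_1$ converges in norm to a compact form by (C), and $(A_h-1)w/\epsilon\rightharpoonup0$.

Since $G(f)=O(\epsilon)$, replacing $\Lambda S$ by $\Lambda_hS$ in the combined identity costs $O(\epsilon h^2)$. Thus

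$$\langle\operatorname{Re}G(f),\Lambda_hp\rangle+\langle\operatorname{Im}G(f),\Lambda_hq\rangle\le\mathcal D(f)+o(\epsilon^2).$$

It remains to show $\langle\operatorname{Im}G(f),A_hq\rangle\ge-o(\epsilon^2)$. We have $\operatorname{Im}G(f)=\mathcal L_{S_0}q+o(\epsilon)$. Along a subsequence write $q/\epsilon=k+k'$, with $k$ fixed and $k'\rightharpoonup0$. Since $\mathcal L_{S_0}-(1+\xi^2)$ is compact,

$$\epsilon^{-2}\langle\mathcal L_{S_0}q,A_hq\rangle=\langle\mathcal L_{S_0}k,k\rangle+\langle k',A_hk'\rangle_X+o(1)\ge-o(1).\qquad∎$$

## 5. States at the critical energy

Set

$$\rho^2=\frac{\beta}{2c_4},\qquad \gamma=\frac{c_3\rho}{\beta}>0,\qquad E_*=\rho^2M.$$

From now on solutions have energy $\mathcal E=E_*$, and

$$\lambda=\sqrt{E_*}/\|z\|_0,\qquad\epsilon=\lambda^{-1/4}.$$

The symbol $o(\cdot)$ refers to $\lambda\to\infty$, uniformly over the states considered.

Given $\psi,\theta$, define a step function $f$ by

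$$a_n=\rho\lambda^{-3/2}e^{i(\psi-n\theta)}f_n.$$

Let $\hat\xi,\hat\omega,b$ be the step functions with values $n/\lambda,\ \omega_n/\lambda,\ \beta_n/\beta$. By Lemma 2.1, both $\|f\|^2$ and $\|\xi f\|^2$ equal $M+O(\epsilon^4)$. Moreover $K(a)=\beta\rho^2\lambda^{-2}\mathcal K(f)$, where

$$\mathcal K(f)=-\int b|f|^2+\tfrac12H_\lambda(f)+\gamma\epsilon^2\operatorname{Re}\big(e^{i\psi}Z_\lambda(f)\big)+O(\epsilon^4).\tag{5.1}$$

The gradient of the remainder is also $O(\epsilon^4)$ in $X^*$.

Fix $\lambda_0\asymp\lambda$. Let $\chi$ be the indicator of the cells with $n>\lambda_0^{1/2}$, and write $f^\sharp=\chi f=p+iq$.

**Lemma 5.1.** *Let $\lambda$ be large and $|K(a)|\le\lambda^{-5/2}$. There are $\psi,\theta$, unique modulo $2\pi$, such that $\operatorname{dist}_X(f,\mathcal M)=o(1)$ and*

$$\sum_{j\lambda_0<n\le(j+1)\lambda_0}\operatorname{Im}f_n=0\qquad(j=1,2).\tag{5.2}$$

*For this choice, $\|f-f^\sharp\|_X\lesssim\epsilon$, and $f^\sharp=S+w$ satisfies the hypotheses of Lemma 4.1. Moreover*

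$$-o(\epsilon^2)\le\mathcal D(f^\sharp)\le\gamma\epsilon^2Z(S)\cos\psi-\mathcal K(f)+o(\epsilon^2).\tag{5.3}$$

*Proof.* Put $y=\|f-f^\sharp\|^2$. On the support of $f-f^\sharp$ we have $\xi\lesssim\epsilon^2$, and on the support of $f^\sharp$ we have $b=1+O(\epsilon^4)$. So $\|\xi f^\sharp\|^2=M+O(\epsilon^4)$. By (3.1) and (5.1), for some $c>0$,

$$\|f^\sharp\|^2-\tfrac12H_\lambda(f^\sharp)+cy\le\gamma\epsilon^2\operatorname{Re}(e^{i\psi}Z_\lambda(f))-\mathcal K(f)+O(\epsilon^2\sqrt y+\epsilon^4)\lesssim\epsilon^2.\tag{5.4}$$

Apply Lemma 3.1(b) to the same sequence at the scale $\lambda\|\xi f^\sharp\|/\|f^\sharp\|\gtrsim\lambda$. It gives $\frac12H_\lambda(f^\sharp)\le(1+o(1))\|f^\sharp\|^2$. Hence $y\to0$ and $H_\lambda(f^\sharp)\to2M$. So some modulation of $f$ is $o(1)$-close to an $S_0\in\mathcal M$.

Let $J_1,J_2$ be the two intervals corresponding to (5.2). The matrix with rows $(\int_{J_j}S_0,\int_{J_j}\xi S_0)$ is uniformly invertible, because $S_0>0$ and $J_1$ lies to the left of $J_2$. The implicit function theorem gives (5.2), with local uniqueness. Two modulations that bring $f$ close to $\mathcal M$ differ by $o(1)$ in $(\psi,\lambda\theta)$, since the elements of $\mathcal M$ are positive. This gives uniqueness.

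Let $\Delta=\|G(f^\sharp)\|_{X^*}=o(1)$. By Lemma 3.2 and (3.2),

$$|(H_\lambda-H)(f^\sharp)|\lesssim\epsilon^4+\Delta^4,\qquad\|\nabla(H_\lambda-H)(f^\sharp)\|_{X^*}\lesssim\epsilon^4+\Delta^3.\tag{5.5}$$

The polynomial $\Phi=\frac1{2M}\|\cdot\|_X^4-H$ is nonnegative, so $\|\nabla\Phi\|_{X^*}^2\lesssim\Phi$ on bounded sets. At $f^\sharp$,

$$\Phi=2\mathcal D+O(y^2+\epsilon^4),\qquad\nabla\Phi=2G+O(y+\epsilon^4).$$

With (5.4) and (5.5), this yields $\Delta^2+y\lesssim\epsilon^2+\Delta^4+y^2$. Hence $\Delta^2+y\lesssim\epsilon^2$.

By Lemma 3.1(c), compactness, and the invertibility of the matrix above, $\mathcal L_{S_0}$ is uniformly coercive on $X$ under the conditions (5.2). Since $\operatorname{Im}G(f^\sharp)=\mathcal L_{S_0}q+o(\|q\|_X)$, we get $\|q\|_X\lesssim\epsilon$. We may therefore take for $S$ the real part of the function given by Lemma 3.2.

The upper bound in (5.3) follows from (5.4) and (5.5). The lower bound follows from Lemma 3.1(a). ∎

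## 6. The slow dynamics

Define

$$m=\sum\omega_n|a_n|^2,\qquad \Theta=\arg Z(a),\qquad \eta(t)=|\mathfrak e(t)|_{\lambda(t)}.$$

By (2.2), the integral of $\eta$ over a unit time interval is $O(\lambda^{-2})$.

**Proposition 6.1.** *Consider a time interval on which $\lambda\asymp\lambda_0$ is large and $|K|\le\lambda^{-5/2}$. Then $m\asymp1/\lambda$, and there are functions $\varkappa(t)\asymp1$ and $\Psi(t)=\Theta(t)+o(1)$ such that:*

*(a) $\cos\Theta\ge-C\lambda^{5/2}|K|-o(1)$;*

*(b) $\dot m/m=-\varkappa\lambda^{-3/2}\sin\Theta+o(\lambda^{-3/2})+O(\eta)$;*

*(c) $\dot\Psi\le-\frac12\varkappa\lambda^{-3/2}\cos\Theta+C\lambda|K|+o(\lambda^{-3/2})+C\eta$;*

*(d) if the interval has length at most $\lambda_0^{3/2}$, then $K$ varies by $o(\lambda_0^{-5/2})$.*

*Proof.* Use the parameters $\psi,\theta$ of Lemma 5.1, which are $C^1$ in time by the implicit function theorem. Put $Q=\int\hat\omega|f|^2$. Then $m=\rho^2Q/\lambda$, $Q\asymp1$, $Z(S)\asymp1$ and $\Theta=\psi+o(1)$. Statement (a) follows from (5.3).

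With $h=\lambda_0^{-1/6}$, define

$$\mathcal V=\langle\xi q,\Lambda_hp\rangle=O(\epsilon),\qquad\Psi=\psi+2\mathcal V/Q,\qquad\varkappa=\beta\gamma Z(S)/Q.$$

The ratio $\mathcal V/Q$ does not depend on the scale used to define $f$, because $\Lambda_h$ commutes with dilations. So when differentiating at a given instant we may freeze $\lambda$. Then $f\in C(X)\cap C^1(L^2)$, which suffices to differentiate $\mathcal V$.

**The equation for $f$.** Let a prime denote $\beta^{-1}\lambda\,\partial_t$, and write $\dot\theta=1+\beta\lambda^{-2}(1+\vartheta)$. Equation (2.2) becomes

$$if'=\hat\omega^{-1}\big(\nabla\mathcal K-\hat\xi\hat\omega f\big)+(\psi'-\vartheta\hat\xi)f+O_X(\lambda\eta).\tag{6.1}$$

By Lemma 5.1 and (5.5),

$$\|\nabla\mathcal K-\hat\xi\hat\omega f\|_{X^*}\lesssim\epsilon.\tag{6.2}$$

Differentiating (5.2) therefore gives

$$|\psi'|+|\vartheta|\lesssim\epsilon+\lambda\eta.\tag{6.3}$$

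**Proof of (b).** The phase-invariant terms of (5.1) do not change $Q$. Thus

$$Q'=2\operatorname{Im}\int\bar f\,\nabla\mathcal K+O(\lambda\eta)=-\gamma\epsilon^2Z(S)\sin\psi+o(\epsilon^2)+O(\lambda\eta),$$

which is (b).

**Proof of (c).** Multiplying (6.1) by $\xi\chi$ gives

$$i\xi(f^\sharp)'=-G(f^\sharp)+(\psi'\xi-\vartheta\xi^2)f^\sharp+\gamma\epsilon^2\nabla\operatorname{Re}(e^{i\psi}Z)(S)+\epsilon^2R+O_{X^*}(\lambda\eta),\tag{6.4}$$

where $R$ is bounded in $X^*$ and tends weakly to zero as $\lambda\to\infty$. To see this, we list the replacements made.

- The multiplier $\epsilon^{-2}\chi(\xi/\hat\omega-1)$ is bounded and tends to zero pointwise.
- We have $\chi(b-1)=O(\epsilon^4)$ and $\hat\xi-\xi=O(\epsilon^4)$.
- By (3.1) and (5.5), $\frac12\nabla H_\lambda(f)=\mathcal N(f^\sharp)+O(\epsilon^3)$.
- By (3.1), $|\langle(1-\chi)\mathcal N(f^\sharp),k\rangle|\lesssim\epsilon^2\|(1-\chi)k\|$.
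- Finally, $Z_\lambda\to Z$ pointwise, $f-S\to0$, and $S$ converges along subsequences.

Since $Y_h$ is antisymmetric, $\mathcal V'=\langle\xi q',\Lambda_hp\rangle-\langle\xi p',Y_hq\rangle$. Insert (6.4). Up to errors $o(\epsilon^2)+O(\lambda\eta)$, the terms contribute as follows.

- The term $G$ contributes the left side of (4.2), which is at most $\mathcal D(f^\sharp)$.
- The modulation term contributes $-\frac12Q\psi'$. This uses (4.1), (6.3), $\langle\xi^2p,\Lambda_hp\rangle=0$ and $\langle\xi p,p\rangle=Q+O(\epsilon^2)$.
- The cubic term contributes $-\frac12\gamma\epsilon^2\cos\psi\;dZ(S)\Lambda S=-\frac54\gamma\epsilon^2Z(S)\cos\psi$.
- The term $\epsilon^2R$ is negligible, by (4.1) and the subsequential convergence of $\Lambda S$ in $X$.

Using (5.3), we obtain

$$\mathcal V'+\tfrac12Q\psi'\le-\tfrac14\gamma\epsilon^2Z(S)\cos\psi-\mathcal K+o(\epsilon^2)+C\lambda\eta.$$

Since $\mathcal VQ'=O(\epsilon^3+\lambda\eta)$, this proves (c).

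**Proof of (d).** Put

$$\Omega=\frac{\beta}{E_*}\sum_{n>\lambda_0^{7/8}}|a_n|^2=\beta\lambda^{-2}(1+o(1)).$$

On these modes $\hat\omega^{-1}\lesssim\lambda^{1/8}$. So (6.1) and (6.2) give $|\dot\Omega|\lesssim\lambda^{-3-1/8}+\lambda^{-2}\eta$.

The field $\mathcal X_{P+K}$ conserves both $P$ and $K$, by the invariance in Lemma 2.1(i). By (6.2), the functional $dK-\Omega\,dP$ has norm $o(\lambda^{-2})$ with respect to $|\cdot|_\lambda$. Since $P-E_*=O(\lambda^{-1})$,

$$\Big|\frac d{dt}\big(K-\Omega(P-E_*)\big)\Big|\le o(\lambda^{-2})\,\eta+o(\lambda^{-4}).$$

Integrating, and using $\Omega(P-E_*)=O(\lambda^{-3})$, proves (d). ∎

## 7. Proof of Theorem 1

**Step 1: final data.** Fix $S\in\mathcal M$, which is regular by Lemma 3.2. For large $\ell$, let $S_n$ be its cell means at scale $\ell$. The resulting step function is $S+O_X(\ell^{-1/2})$. This follows from $S\lesssim\xi$ for $\xi\le\ell^{-1/2}$ and from Poincaré's inequality on the remaining cells.

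Take

$$z_n(0)=i\,c_\ell\,\rho\,\ell^{-3/2}S_n,$$

with $c_\ell=1+O(\ell^{-1/2})$ chosen so that $\mathcal E=E_*$. Then $\lambda(0)=\ell(1+o(1))$ and $\|z(0)\|_2\lesssim\ell$.

Evaluate (5.1) at scale $\ell$ with $\psi=\pi/2$ and $\theta=0$. Here $f=S+O(\ell^{-1/2})$ and $\|\xi f\|^2=M+O(\ell^{-1})$. Since $G(S)=0$ and $\mathcal D(S)=0$, we get $\mathcal D(f)=O(\ell^{-1})$. Replacing $b$ by $1$ and $H_\ell$ by $H$ costs $O(\ell^{-1})$, and $\operatorname{Re}(iZ_\ell(f))=o(1)$. Hence

$$K(0)=o(\ell^{-5/2}),\qquad\Theta(0)=\pi/2+o(1).$$

**Step 2: backward bootstrap.** Fix a large $\lambda_*$ and let $\ell\ge2\lambda_*$. Consider the maximal interval $[t_1,0]$ on which

$$\lambda\ge\lambda_*,\qquad|K|\le\lambda^{-5/2},\qquad|\Theta-\pi/2|\le\pi/4.$$

In this step $o(1)\to0$ as $\lambda_*\to\infty$, uniformly in $\ell$.

By Proposition 6.1(b), the derivative of $m^{-3/2}$ lies between two positive constants, up to an error whose integral over a unit interval is $O(\lambda^{-1/2})$. Therefore

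$$\lambda(t')^{3/2}\asymp\lambda(t)^{3/2}+(t'-t)\qquad(t_1\le t\le t'\le0).\tag{7.1}$$

In particular $t_1$ is finite.

Cover $[t,0]$ by consecutive intervals, each of length $\lambda^{3/2}$ evaluated at its left endpoint, except that the last may be shorter. By (7.1), $\lambda$ varies by a bounded factor on each interval and grows geometrically along the covering. Summing (d) gives

$$|K(t)|=o(\lambda(t)^{-5/2}).$$

By (a), it follows that $\Theta\le\pi/2+o(1)$.

Suppose $\Theta(t_1)=\pi/4$, and put $\lambda_0=\lambda(t_1)$. Let $t_2>t_1$ be the first time at which either $\Theta=\pi/3$ or $t_2-t_1=\lambda_0^{3/2}$. We have $t_2<0$, because $\Theta(0)>\pi/3$. On $[t_1,t_2]$ we have $\cos\Theta\ge1/2$, so (c) yields

$$\Theta(t_2)\le\pi/4-c(t_2-t_1)\lambda_0^{-3/2}+o(1).$$

In the first case this contradicts $\Theta(t_2)=\pi/3$. In the second it contradicts $\Theta(t_2)\ge\pi/4$.

The only remaining possibility is $\lambda(t_1)=\lambda_*$. Translate time so that $t_1$ becomes $0$. We obtain solutions on intervals $[0,T]$, with $T\asymp\ell^{3/2}\to\infty$, such that

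$$\lambda(t)\asymp(1+t)^{2/3}\qquad(0\le t\le T)\tag{7.2}$$

uniformly in $\ell$.

**Step 3: regularity.** Let $\Pi_N$ be the projection onto $N\le n<2N$, for dyadic $N$. By Lemma 5.1 and the bound $\|\xi^2S\|\lesssim1$,

$$\|\Pi_Nz(t)\|_1\lesssim\min(1,\lambda(t)/N)+(1+t)^{-1/6}.$$

At $t=T$ the last term can be omitted, by Step 1. The second bound in (2.5) and Duhamel's formula give, for $t\le t'\le T$,

$$\|\Pi_Nz(t)\|_1\le\|\Pi_Nz(t')\|_1+C(1+t')/N.$$

If $t\ge N^{6/7}$, use the first estimate directly. Otherwise use both, with $t'=\min(T,N^{6/7})$. In either case,

$$\|\Pi_Nz(t)\|_1\lesssim\min(1,\lambda(t)/N)+N^{-1/7}.$$

Summing over $N$ gives

$$\|z(t)\|_s\lesssim_s\lambda(t)^{s-1}\qquad(1<s<8/7).\tag{7.3}$$

**Step 4: the limit.** By (7.3), the initial data are precompact in $h^1$. Take a convergent subsequence as $\ell\to\infty$. By continuity of the flow, the limiting solution has energy $E_*$ and satisfies (7.2) and (7.3) for all $t\ge0$.

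Thus $\|z\|_0\asymp\lambda^{-1}$ and $\|z\|_1\asymp1$. Interpolating these with (7.3) gives $\|z\|_s\asymp\lambda^{s-1}$ for every $0\le s<8/7$. Finally, $E_*=\beta M/(2c_4)$ is a universal multiple of $|\int V\,dr|$. ∎

## 8. Proof of Theorem 2

**(a)** Here $\omega_n^2=n^2-(1-\mu)/4$, so $-1/4<\delta_n<0$ and (H1)–(H3) hold. When $W=c\cos r$, odd reflection across the equator gives a solution on $\mathbb S^3$.

**(b)** On odd radial functions, $3$ is a simple eigenvalue of $-\Delta$, with eigenfunction $\cos r$. Bifurcation from a simple eigenvalue [16] gives an analytic branch of odd static solutions

$$\phi_\alpha=\alpha\cos r+O(\alpha^3),\qquad\mu=-3-\tfrac12\alpha^2+O(\alpha^4).$$

The coefficient $\frac12$ is $\int_{\mathbb S^3}\cos^4r\big/\int_{\mathbb S^3}\cos^2r$.

Odd radial perturbations of $\phi_\alpha$ solve (1.2) with $V=\mu-1+3\phi_\alpha^2$ and $W=3\phi_\alpha$. For small $\alpha>0$ we have $V<0$ and $W(0)>0$. Eigenvalue perturbation theory gives

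$$\omega_1=\tfrac12\alpha+O(\alpha^3),\qquad\omega_n=\sqrt{n^2-1}+O(\alpha^2)\quad(n\ge2).$$

Moreover $\partial_\alpha\omega_1=\frac12+o(1)$, and $\partial_\alpha\omega_n=O(\alpha)$ uniformly for $n\ge2$. So (H1) and (H2) hold.

A sum in (H3) has the form $j\delta_1+\sum\pm\delta_{n_i}$ with all $n_i\ge2$.

If $j=0$, then at $\alpha=0$ its modulus is either $4(2-\sqrt3)>1.07$ or at most $3(2-\sqrt3)+(3-\sqrt8)<0.98$. The first value is also less than $1.08$. So for small $\alpha$ the sum is not a nonzero integer.

If $j\ne0$, the sum is strictly monotone in $\alpha$ on an interval $(0,\alpha_0)$ independent of the indices. It therefore takes integer values at only finitely many $\alpha$.

There are countably many such sums, so (H3) holds outside a countable set of $\alpha$. Apply Theorem 1, reflect, and add $\phi_\alpha$. ∎

## 9. Proof of Theorem 3

Write $u(\zeta)=\sum a_n\zeta^n$, and let $B(\zeta)=(\zeta+p)/(1+p\zeta)$ with $0<p<1$.

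The map $u\mapsto u\circ B-u(B(0))$ is a symmetry of (1.1); compare [17]. Indeed, the Hankel matrix of $a$ has generating kernel $(u(\zeta)-u(\zeta'))/(\zeta-\zeta')$. The map acts on each variable of this kernel by the unitary operator $F\mapsto(B')^{1/2}F\circ B$ of the Hardy space. So it preserves $H$ and $\sum n|a_n|^2$. Being complex linear, it also preserves the symplectic form.

Take initial data $u=\zeta+AN^{-s}\zeta^N\Phi(\zeta)$, where $A>0$ and the polynomial $\Phi$ are fixed and $N\to\infty$. Let $w=(a_n)_{n\ge2}$. As long as $t\lesssim N^2$ and $\|w\|_{\ell^1}\le 2\|w(0)\|_{\ell^1}$, equation (1.1) gives

$$|a_1|^2=1+O(N^{2-2s}),\qquad i\dot w_n=\frac2nw_n+O_{\ell^1}(N^{-2s}).$$

Since $s>2$, this bootstrap closes, and $w_n(t)=e^{-2it/n}w_n(0)+o_{\ell^1}(N^{-s})$. At $T=\pi N^2/2$ we get

$$u(T)=a_1(T)\zeta+(-1)^NAN^{-s}\zeta^N\Phi(-\zeta)+o_{\ell^1}(N^{-s}).$$

Now compose with $B$. As $N\to\infty$,

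$$N^{-2s}\|B^N\,\Phi\circ B\|_{H^s(\mathbb T)}^2\to I(\Phi):=\int_{\mathbb T}|\Phi|^2\,|B'\circ B^{-1}|^{2s-1}.$$

By the corresponding $H^{s+1}$ bound, all but an arbitrarily small fraction of this norm lies at frequencies $O(N)$. On those frequencies the error term contributes $o(1)$, because composition with $B$ is bounded on $L^2(\mathbb T)$.

For large $A$, and then large $N$, the squared $h^s$ norm of the transformed solution therefore grows by a factor of at least $\frac12I(\Phi(-\cdot))/I(\Phi)$. With $\Phi=(1+\zeta)^k$ and $k\to\infty$, the ratio $I(\Phi(-\cdot))/I(\Phi)$ tends to $\big(\frac{1+p}{1-p}\big)^{4s-2}$. This is arbitrarily large as $p\to1$. The scaling $a(t)\mapsto ca(c^2t)$ completes the proof. ∎

A complete cascade is impossible for (1.1) itself. There $H>0$ and $\|a\|_1$ are conserved, and the inequality $H\le\|a\|_{1/2}^4\le\|a\|_0^2\|a\|_1^2$ from [2] bounds $\|a\|_0$ from below. Whether (1.1) has a single unbounded orbit for some $s>1$ remains open.
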